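# The exact price of a unique Nash equilibrium, and a proof of the hyperstability conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** A designer may duplicate the actions of a finite game and then change its payoffs. We determine exactly how large a change is needed to force all Nash equilibria into a given target set, or to leave exactly one equilibrium with prescribed behavior and payoffs. The answer holds for every game with at least two players, and it extends to finite-horizon Markov games. The number of duplicates needed depends only on the size of the game. The zero-cost case proves, for all finite games, the conjecture of Govindan–Wilson and Hauk–Hurkens that an equilibrium component is hyperstable if and only if its index is nonzero. For two players, deciding the price and deciding hyperstability are both PSPACE-complete.

## 1. Previous work

**Game modification.** Wu et al. [W] ask for the cheapest payoff change that makes a target profile the unique equilibrium, with a target value. They solve this for two-player zero-sum Markov games, where the two target supports must have equal size (see also [Kr]). They leave open general-sum games, more players, and sets of targets. Work on general-sum games installs pure targets through dominance, for example [MT, GC].

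**Hyperstability.** Even the question of which equilibria can be removed at arbitrarily small cost has been open. Components of nonzero index cannot be removed [R]. Govindan and Wilson conjectured in 1997 that all others can. Hauk and Hurkens [HH] found a counterexample and recast the conjecture to allow duplicate strategies: *a component is hyperstable, in the sense of Kohlberg and Mertens [KM], if and only if its index is nonzero.* See [PP] for this history. The best previous results are as follows.

- Govindan and Wilson [GW] proved the equivalence for the stronger property of *uniform* hyperstability. (A 2004 working paper announced it for hyperstability.) Their equivalent game depends on the size of the perturbation, whereas the conjecture requires one equivalent game for all sizes.
- Govindan, Laraki and Pahl [GLP1] prescribe the equilibria that appear near each component, again in an equivalent game that depends on the size of the perturbation.
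- Pahl and Pimienta [PP] proved the conjecture for generic two-player extensive-form games.
- Pahl [P] settled isolated completely mixed equilibria whose Jacobian has corank one.

## 2. Results

A game $G$ has $n\ge2$ players, disjoint finite action sets $A_i$, and payoffs $u_i$. Its *format* is $(|A_1|,\dots,|A_n|)$. Put $A=\bigcup_iA_i$, $m=|A|$ and $X=\prod_i\Delta(A_i)\subset\mathbb R^A$. For $a\in A_i$ let $v_a(x)=u_i(a,x_{-i})$. Norms are sup norms, and equilibria are mixed Nash equilibria.

The game $G^K$ has action sets $A_i\times\{1,\dots,K\}$. Its payoffs ignore the second coordinate, the *label*. A mixed profile of $G^K$ *induces* a point of $X$ by forgetting labels. A *modification* of $G^K$ adds a function $t_i$ to each payoff function, at *cost* $\max_i\|t_i\|$. It *implements* $S\subseteq X$ if each of its equilibria induces a point of $S$.

For $c\ge0$, consider the well-supported approximate equilibria
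$$W_c=\{x\in X:\ v_a(x)\ge\max_{b\in A_i}v_b(x)-2c\ \text{ whenever }a\in A_i,\ x_a>0\}.$$
This set is compact and semialgebraic, so it has finitely many connected components. The *index* of a component is the sum of the indices of the equilibrium components it contains. Call it *charged* if its index is nonzero.

For $w\in\mathbb R^n$ put
$$d(x,w)=\max_i\max\Big\{\max_{a\in A_i}v_a(x)-w_i,\ \ w_i-\min_{a\in\operatorname{supp}x_i}v_a(x)\Big\}.$$
Then $x\in W_c$ if and only if $d(x,w)\le c$ for some $w$.

**Theorem 1.** *For every format there is an integer $K$ such that the following hold for every game $G$ of that format, every $c\ge0$ and every $S\subseteq X$.*

*(a) If, for any $L$, a modification of $G^L$ of cost at most $c$ implements $S$, then $S$ meets every charged component of $W_c$. An equilibrium of it that induces $x$ and pays $w$ satisfies $d(x,w)\le c$.*

*(b) If $S$ meets every charged component of $W_c$, then for every $\varepsilon>c$ some modification of $G^K$ of cost less than $\varepsilon$ implements $S$.*

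*(c) If in (b) $S=\{x\}$ and $d(x,w)\le c$, the modification can be chosen to have exactly one equilibrium, with payoff vector $w$.*

The condition in (b) persists as $c$ grows. So the infimum cost of implementing $S$ is
$$\kappa(S)=\inf\{c\ge0:\ S\text{ meets every charged component of }W_c\},$$
and the infimum cost of a unique equilibrium with behavior $x$ and payoffs $w$ is
$$\pi_G(x,w)=\max\{\kappa(\{x\}),\,d(x,w)\}.$$
Every nonempty target is feasible, because $W_c=X$ for large $c$.

We next recall hyperstability. Two mixed strategies are *equivalent* if they give every player the same payoff against all opposing strategies. Two games are *equivalent* if they agree after deleting pure strategies that are equivalent to mixtures of others.

Let $T$ be a closed set of equilibria that is closed under equivalence, as every component is. It is *essential in* an equivalent game $\bar G$ if, for every neighborhood of the corresponding set in $\bar G$, all games close enough to $\bar G$ have an equilibrium in that neighborhood. A *hyperstable set* is a minimal such $T$ that is essential in every equivalent game [KM].

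**Theorem 2.** *For every finite game and every such $T$, the following are equivalent:*

1. *$T$ is essential in every equivalent game;*
2. *$T$ is essential in the single game $G^K$;*
3. *$T$ contains an equilibrium component of nonzero index.*

*Hence the hyperstable sets are exactly the components of nonzero index.*

This proves the conjecture, including the version for connected sets stated in [GLP2].

**Theorem 3.** *Given a rational bimatrix game and a rational profile $x$, it is PSPACE-complete to decide whether $x$ lies in a hyperstable set. It is also PSPACE-complete to decide whether $\kappa(\{x\})\le c$ for a given rational $c\ge0$, even when $c=0$.*

Section 9 gives the price for zero-sum games and for Markov games.

**Scope.** Unlike [W], we allow labels, use only the sup-norm cost, and place no bounds or zero-sum constraint on the modified payoffs. Labels are necessary: with $K=1$, part (b) fails by [HH] and part (c) fails by [Kr]. We give no explicit bound on $K$.

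**Method.** Giving action-dependent bonuses through duplicates, and cancelling equilibria with Hopf's theorem, are ideas from [GW, GLP1]. Those papers use fine triangulations whose size depends on the cost. We instead control each bonus by the signs of boundedly many test functions, and let the players evaluate the tests themselves. As the cost shrinks, the coefficients of the tests change, but their number and degrees stay bounded.

## 3. Tools

**The index** [R, GW, DG]. The indices of the equilibrium components sum to $1$, and they are the same in equivalent games. Along a path of games with no equilibrium on the boundary of a relatively open set of profiles, the total index in that set is constant. A dense set of games has finitely many equilibria, each of index $\pm1$.

**The equilibrium manifold** [KM]. For $g\in\mathbb R^A$, let $G\oplus g$ pay an extra bonus $g_a$ for playing $a$. Set
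$$\mathcal E=\{(x,g):x\text{ is an equilibrium of }G\oplus g\},\qquad E_c=\{(x,g)\in\mathcal E:\|g\|\le c\}.$$
Let $r$ be the Euclidean projection onto $X$. The map $(x,g)\mapsto z=x+v(x)+g$ is a homeomorphism $\mathcal E\to\mathbb R^A$, which we use to orient $\mathcal E$. Its inverse is
$$x=r(z),\qquad g=F(z):=z-r(z)-v(r(z)).$$
The index of a component $C$ equals the local degree of the map $g:\mathcal E\to\mathbb R^A$ at $C\times\{0\}$ [DG]. This also follows from commutativity of the fixed point index, applied to the Nash map $r\circ(\mathrm{id}+v)$.

**Hopf's theorem** [Hi, Ch. 5]. Let $\mathcal M$ be a compact connected oriented $m$-manifold with boundary, where $m\ge2$. A map $\partial\mathcal M\to\mathbb R^m\setminus\{0\}$ of total degree zero extends to a map $\mathcal M\to\mathbb R^m\setminus\{0\}$.

**Hardt's theorem** [BCR, 9.3.2]. The target of a continuous semialgebraic map has a finite semialgebraic partition such that, over each part, the map is semialgebraically homeomorphic to a product projection. The trivializations can be chosen to respect finitely many given semialgebraic subsets of the domain.

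**The finiteness theorem** [BCR, 2.7.2]. An open semialgebraic subset of Euclidean space is a finite union of sets $\{P_1>0,\dots,P_k>0\}$, with the $P_l$ polynomials.

By Hardt's theorem, the number of equilibrium components is at most some $J_0$ that depends only on the format. A nearby generic game has at least $|\operatorname{ind}C|$ equilibria near each component $C$. Therefore
$$\sum_C|\operatorname{ind}C|\le J_0.\tag{1}$$

## 4. The lower bound

*Proof of Theorem 1(a).* Let $t$ be the modification, and consider $G^L+st$ for $s\in[0,1]$. Suppose an equilibrium induces $x$ and pays $w$. Every copy of an action $a$ earns within $c$ of $v_a(x)$. Hence $d(x,w)\le c$, and so $x\in W_c$.

Let $D$ be a charged component. Take a neighborhood $O$ of $D$, open in $X$, whose closure meets $W_c$ only in $D$. For no $s$ is there an equilibrium on the boundary of the set of profiles that induce points of $O$. At $s=0$ this set has index $\operatorname{ind}D\ne0$. So at $s=1$ some equilibrium induces a point of $D$, and that point lies in $S$. ∎

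Sections 5–8 prove (b) and (c). Fix $\gamma$ with $c<\gamma<\varepsilon$.

## 5. A vector field with prescribed zeros

A *parameter* is a tuple $\theta=(u,\gamma,p^1,\dots,p^J)$. Here $u$ is a game of the given format, $\gamma>0$, $1\le J\le J_0$, and the $p^j=(x^j,g^j)$ are distinct points of the set $E_\gamma$ of that game. We write $E(\theta)$ for this compact set.

A *field* for $\theta$ is a continuous map $\phi:E(\theta)\to\mathbb R^A$ with three properties.

- **(F1)** Its zeros are exactly $p^1,\dots,p^J$.
- **(F2)** At $p=(x,g)$: if $\phi_a(p)=\|\phi(p)\|$ then $g_a\ne-\gamma$, and if $\phi_a(p)=-\|\phi(p)\|$ then $g_a\ne\gamma$.
- **(F3)** Near $p^j$, each $\phi_a$ has the same sign as a function $\psi^j_a$, which is one of $\pm(x_a-x_a^j)$ and $\pm(g_a-g_a^j)$.

**Lemma 4.** *Under the hypothesis of (b), some parameter $(u,\gamma,p^1,\dots,p^J)$ with all $x^j\in S$ has a field. Under the hypothesis of (c), we can take $J=1$, with $x^1=x$ paying $w$ in $G\oplus g^1$.*

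*Proof.* **Choosing the points.** If $d(x,w)\le c$, define
$$g_a=\min\{c,\ w_i-v_a(x)\}\qquad(a\in A_i).\tag{2}$$
Then $(x,g)\in E_c$, and $x$ pays $w$ in $G\oplus g$. Thus $E_c$ projects onto $W_c$. The fibers are convex and $E_c$ is compact, so each component of $W_c$ has connected preimage.

Let $U=\{(x,g)\in\mathcal E:\|g\|<\gamma\}$. This set is open in $\mathcal E$ and has finitely many components. On a component $U'$, let $e$ be the degree of $g$ over $0$. It is the sum of the indices of those components of $W_c$ whose preimages lie in $U'$.

If $e\ne0$, one of those components is charged, so $U'$ contains some $(x,g)\in E_c$ with $x\in S$. Lower the bonuses of the unused actions slightly, making them strictly inferior. By adding small constants to all bonuses, obtain $|e|$ distinct such points of $U'$ over $x$. Assign each the sign of $e$. Doing this for every $U'$ gives $p^1,\dots,p^J$. We have $J\le J_0$ by (1), and $J\ge1$ because the degrees sum to $1$.

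In case (c), the fiber of $E_c$ over $x$ is connected. So only one $U'$ has nonzero degree, and that degree is $1$. Use (2) and add no constant.

**Local charts.** Near $p^j$, all points of $\mathcal E$ have the same support as $x^j$. Form $I_j\subset A$ by deleting one action of each player from this support. Put
$$\psi_a^j=x_a-x_a^j\quad(a\in I_j),\qquad\psi_a^j=g_a-g_a^j\quad(a\notin I_j).$$
These functions form a chart of $\mathcal E$ at $p^j$. Indeed, they determine $x$, the indifference equations determine the remaining bonuses, and the unused actions stay strictly inferior. Reverse one coordinate if necessary, so that the local degree of $\psi^j$ is the sign assigned to $p^j$.

**Extension.** In each $U'$, take a compact connected smooth $m$-manifold with boundary (in the coordinates $z$) whose interior contains all zeros of $g$ in $U'$ and all $p^j\in U'$. Remove a small open ball around each $p^j$. The remaining manifold $\mathcal M$ is connected, since $m\ge2$.

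Set $\phi=\psi^j$ on the closed balls, and $\phi=g$ outside the interiors of the original manifolds. The total degree on $\partial\mathcal M$ is $e-e=0$. By Hopf's theorem, $\phi$ extends over $\mathcal M$ without zeros. This gives (F1) and (F3). If $|g_a|=\gamma$, then $p\notin U$, so $\phi(p)=g$. This gives (F2). ∎

## 6. A feedback rule of bounded size

For $n\ge3$, a *test* is any polynomial in $p=(x,g)$.

For $n=2$, divide the coordinates into two *sides*:
$$\big(x_1,(g_b)_{b\in A_2}\big)\qquad\text{and}\qquad\big(x_2,(g_a)_{a\in A_1}\big).$$
A *test* is then an affine function of the coordinates of a single side.

A test $P$ *separates* $(p,p')$ if $P(p)P(p')<0$. The *markers* of $\theta$ are the tests $g_a\pm\gamma$, $x_a-x_a^j$ and $g_a-g_a^j$.

**Lemma 5.** *The parameters of a given format fall into finitely many classes, each with constant $J$, with the following property. For any $\theta_0$ in a class, there are homeomorphisms $H_\theta:E(\theta_0)\to E(\theta)$, for all $\theta$ in that class, such that:*

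*(i) $H_\theta$ preserves the signs of corresponding markers;*

*(ii) for every compact $\mathcal R\subset E(\theta_0)^2$ disjoint from the diagonal, there is an $M$ such that, for every $\theta$ in the class, some family of at most $M$ tests of degree at most $M$ separates all pairs $(H_\theta p,H_\theta p')$ with $(p,p')\in\mathcal R$.*

*Proof for $n\ge3$.* For each $J$, apply Hardt's theorem to the projection $\{(\theta,p):p\in E(\theta)\}\to\{\theta\}$, respecting the sign sets of the markers. This gives the classes and maps $H_\theta$ satisfying (i). Over each class, $(\theta,p)\mapsto(\theta,H_\theta p)$ is a semialgebraic homeomorphism.

Cover $\mathcal R$ by finitely many products $B\times B'$, where $B$ and $B'$ are intersections of $E(\theta_0)$ with disjoint open balls. It suffices to treat one product.

The set $\mathbf B=\{(\theta,H_\theta p):p\in B\}$ and the analogous set $\mathbf B'$ are disjoint, semialgebraic, and relatively open in the total space over the class. Each is therefore the intersection of that space with an open semialgebraic set. Apply the finiteness theorem to these two open sets.

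Take $b\in\mathbf B$ and $b'\in\mathbf B'$. Some set $\{P_1>0,\dots,P_k>0\}$ in the description of $\mathbf B$ contains $b$ and not $b'$. So one of its polynomials satisfies $P(b)>0\ge P(b')$. Likewise, a polynomial in the description of $\mathbf B'$ satisfies $P'(b')>0\ge P'(b)$. Then $P-P'$ is positive at $b$ and negative at $b'$. There are finitely many such differences, and fixing $\theta$ in them gives the tests.

*Proof for $n=2$.* Side 1 ranges over the polytope $\Lambda_1=\Delta(A_1)\times[-\gamma,\gamma]^{A_2}$. List the following affine functions on it:

- $x_a$, for $a\in A_1$;
- $v_b(x)+g_b-v_{b'}(x)-g_{b'}$, for $b,b'\in A_2$;
- the markers belonging to side 1.

Define $\Lambda_2$ and its list symmetrically. Put two parameters in the same class if they have the same $J$ and realize the same sets of sign vectors on each side. There are finitely many classes.

The sets of constant sign vector are the relatively open cells of a polytopal subdivision of $\Lambda_i$. One cell is a face of another exactly when its sign vector arises by changing some entries to zero. So, within a class, the subdivisions have the same face poset. Sending barycenters to barycenters gives a homeomorphism $\Lambda_i(\theta_0)\to\Lambda_i(\theta)$. It preserves sign vectors and is affine on each simplex of the barycentric subdivision.

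Membership in $E(\theta)\subset\Lambda_1\times\Lambda_2$ depends only on the two sign vectors. The product of the two homeomorphisms therefore restricts to an $H_\theta$ satisfying (i).

Let $\rho>0$ be a lower bound for $\|p-p'\|$ on $\mathcal R$. Refine the two barycentric subdivisions for $\theta_0$ to triangulations of mesh less than $\rho/2$. For $(p,p')\in\mathcal R$, on some side the two points lie in disjoint closed simplices. The images of these simplices are again disjoint simplices, so an affine function of that side strictly separates them. One test per disjoint pair of simplices suffices, and the number of pairs does not depend on $\theta$. ∎

For a finite family $\mathcal P$ of tests, call $\tau\in\{\pm1\}^{\mathcal P}$ *consistent with* $p$ if $\tau_PP(p)\ge0$ for all $P\in\mathcal P$. No $\tau$ is consistent with both points of a separated pair.

**Lemma 6.** *There is an $M$, depending only on the format, with the following property. Suppose $\theta$ has a field. Then for each $a\in A$ there are a family $\mathcal P_a$ of at most $M$ tests of degree at most $M$, and a function $h_a:\{\pm1\}^{\mathcal P_a}\to\{\pm\gamma\}$, such that:*

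*(i) if $p=(x,g)\in E(\theta)$ and each $g_a$ is a convex combination of values $h_a(\tau)$ with $\tau$ consistent with $p$, then $p\in\{p^1,\dots,p^J\}$;*

*(ii) if $J=1$, exactly one test in each $\mathcal P_a$ vanishes at $p^1$.*

*Proof.* In each class containing a parameter with a field, fix one such parameter $\theta_0$ and a field $\phi$ for it. Let $N_j$ be open neighborhoods of its zeros on which (F3) holds. Define
$$Z_a^\pm=\{p\in E(\theta_0):\phi_a(p)=\pm\|\phi(p)\|\},\qquad\mathcal R_a=(Z_a^+\times Z_a^-)\setminus\bigcup_j(N_j\times N_j).$$
The sets $Z_a^+$ and $Z_a^-$ meet only at the zeros of $\phi$. So $\mathcal R_a$ is compact and misses the diagonal.

Let $\theta$ be in the class, and put $\Pi=\{p^1,\dots,p^J\}$. Since $H_\theta$ preserves marker signs, it sends the $j$th zero of $\phi$ to $p^j$. Put $C_a^\pm=H_\theta(Z_a^\pm)\setminus\Pi$. These sets cover $E(\theta)\setminus\Pi$. By (F2) and preservation of marker signs,
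$$g_a\ne-\gamma\text{ on }C_a^+,\qquad g_a\ne\gamma\text{ on }C_a^-.\tag{3}$$

Take the tests that Lemma 5 gives for $\mathcal R_a$. By compactness, they still separate the image of $\mathcal R_a$ after sufficiently small constants are added to them. So we may assume that none vanishes at $p^1$. Add the $J$ signed markers of $\theta$ that correspond to $\psi_a^1,\dots,\psi_a^J$, and call the resulting family $\mathcal P_a$. Then (ii) holds. There are finitely many classes, so one bound $M$ serves for all $\theta$.

The family $\mathcal P_a$ separates every pair in $C_a^+\times C_a^-$. Indeed, a pair that does not come from $\mathcal R_a$ comes from some $N_j\times N_j$, and the $j$th added marker separates it by (F3).

Set $h_a(\tau)=-\gamma$ if $\tau$ is consistent with some point of $C_a^+$, and $h_a(\tau)=\gamma$ otherwise. At a point of $C_a^+$, every consistent $\tau$ gives $-\gamma$. At a point of $C_a^-$, every consistent $\tau$ gives $\gamma$. By (3), a point as in (i) lies in none of these sets, so it lies in $\Pi$. ∎

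## 7. The players run the rule

*Proof of Theorem 1(b).* Take $\theta$ from Lemma 4 and its rule from Lemma 6.

**Agents.** We give each player finitely many *agents*, each with a finite set of choices. One of them, the *action agent*, chooses from $A_i$. Player $i$'s strategy space is $Q_i=\Delta(A_i)\times Y_i$, where $Y_i$ is the product of the simplices of her other agents. A *signal* of player $i$ is an affine function on $Q_i$.

Each agent's payoff will be linear in its own mixed choice, independent of the other agents of its owner, and affine in the strategy $q_k\in Q_k$ of each other player. A player receives her action agent's payoff plus $\eta>0$ times the payoffs of her other agents. This defines a game $\Gamma$ on $\prod_iQ_i$ with multi-affine payoffs. A profile is an equilibrium exactly when every agent best responds, so the equilibria do not depend on $\eta$.

A *switch* is an agent that chooses $\pm1$ and receives its choice times a function of the other players' strategies, called its *drive*. We denote a switch and its mean by the same letter. In equilibrium, its mean is the sign of its drive whenever the drive is nonzero.

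**Bonuses.** For each $a\in A_i$, give player $i+1\pmod n$ an *announcer* that chooses $\tau\in\{\pm1\}^{\mathcal P_a}$. Let $g_a$ be the mean of $h_a(\tau)$, which is a signal of player $i+1$. The action agent of player $i$ receives
$$u_i(x)+\sum_{a\in A_i}x_ag_a.$$
Thus $p=(x,g)\in E(\theta)$ in every equilibrium.

**Evaluating tests.** We arrange that in every equilibrium each test value $P(p)$ equals a designated signal. For $n=2$ this already holds, because the coordinates of side $i$ are signals of player $i$.

For $n\ge3$ we use arithmetic gates in the style of [B, DGP]. Let $f$ be multi-affine and independent of $q_i$. Take $k\ne i$ and $B>\max|f|$. Give player $i$ a new switch $\omega$ with drive $f-By$, and give player $k$ a new switch $y$ with drive $\omega$.

If $f>By$ in equilibrium, then $\omega=1$, so $y=1$ and $f>B$, which is impossible. The case $f<By$ is symmetric. Hence $By=f$. Since then $|y|<1$, we also have $\omega=0$.

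A gate can copy a signal from any player to any other, by taking $i$ to be a third player. To add or multiply two signals, copy them to players 1 and 2 and use a gate with $i=3$. All tests can thus be evaluated with a number of gates bounded in terms of $m$ and $M$. By induction along the computation, the equilibrium means of all gate switches are determined by $p$.

**Announcing signs.** Fix $a$ and $P\in\mathcal P_a$. If the signal for $P(p)$ does not belong to the owner of announcer $a$, call it $\rho_P$. Otherwise, give another player a new *relay* switch driven by that signal, and let $\rho_P$ be the relay's mean. Announcer $a$ receives
$$\sum_{P\in\mathcal P_a}\tau_P\rho_P.$$

In equilibrium, $\rho_P$ has the sign of $P(p)$ whenever $P(p)\ne0$. So every $\tau$ that is used is consistent with $p$. Lemma 6(i) gives $p\in\{p^1,\dots,p^J\}$, and hence $x\in S$.

**Labels.** The numbers of agents and of choices are bounded in terms of the format. We can therefore fix $K$, depending only on the format, such that always
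$$K\ge\#\{\text{vertices of }Y_i\}+\dim Y_i+2.$$
Assign to each label of player $i$ a point of $Y_i$, using every vertex. Each pure strategy of $G^K$ then represents a point of $Q_i$. Pay the players as in $\Gamma$.

By multi-affinity, the expected payoffs of a mixed profile are the payoffs of $\Gamma$ at its barycenter. Every vertex of $Q_i$ is available, so the barycenter of an equilibrium is an equilibrium of $\Gamma$. This modification of $G^K$ therefore implements $S$. Its cost is at most $\gamma+O(\eta)$, which is less than $\varepsilon$ for small $\eta$. ∎

## 8. Exactly one equilibrium

*Proof of Theorem 1(c).* Now $J=1$.

**The game $\Gamma$ has a unique equilibrium $q^*$.** In any equilibrium $p=p^1$. This determines the action agents and the gates. It also determines the relays and announced signs for all tests that do not vanish at $p^1$.

By Lemma 6(ii), announcer $a$ has just one remaining test $P$, so it uses at most two sign vectors. The mean of $h_a$ is $g_a^1$, and $|g_a^1|<\gamma$. So the two vectors have opposite values of $h_a$, and their probabilities are positive and uniquely determined. The announcer's indifference forces $\rho_P=0$, which determines the last relay, if there is one.

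At $q^*$, player $i$ receives $w_i+O(\eta)$. Add a constant of size $O(\eta)$ to her payoff so that she receives exactly $w_i$.

**Removing the freedom to correlate.** Different mixed strategies of $G^K$ can still have the same barycenter. We remove this multiplicity with a small penalty.

Write $q_i^*=(x_i,y^*)$. Near $y^*$, the product of simplices $Y_i$ is affinely isomorphic to a neighborhood of $0$ in a cone $\mathbb R^k\times\mathbb R_{\ge0}^l$, with coordinates $(s,t)$. For small $\delta>0$, the inequalities
$$s_\alpha\ge-\delta,\qquad t_\beta\ge0,\qquad\sum_\alpha s_\alpha+\sum_\beta t_\beta\le\delta$$
define a simplex $\Sigma\subseteq Y_i$ that is a neighborhood of $y^*$ in $Y_i$. Use the $\dim Y_i+2$ spare labels for $y^*$ and the vertices of $\Sigma$.

Fix $a_0\in\operatorname{supp}x_i$. Select one pure strategy representing each of the points
$$(a_0,y)\ \text{ with $y$ a vertex of }\Sigma,\qquad(a,y^*)\ \text{ with }a\ne a_0,$$
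and call these strategies *free*. The convex hull $\Sigma_i'$ of these points is a neighborhood of $q_i^*$ in $Q_i$. Indeed, for $(x',y')\in Q_i$ near $q_i^*$, the point $y^*+(y'-y^*)/x'_{a_0}$ lies in $\Sigma$. There are $\dim Q_i+1$ free strategies, so their points are affinely independent.

Charge a penalty $\lambda>0$ for every strategy that is not free. By compactness, the barycenters of all equilibria tend to $q^*$ as $\lambda\to0$. So for small $\lambda$, every equilibrium has each barycenter $q_i$ in the interior of $\Sigma_i'$ relative to $Q_i$.

Player $i$ can achieve $q_i$ without penalty, so she uses only free strategies. Moreover, $q_i$ maximizes her affine $\Gamma$-payoff on $\Sigma_i'$. As $\Sigma_i'$ is a neighborhood of $q_i$, it maximizes that payoff on all of $Q_i$. Hence $q=q^*$, and affine independence determines the mixed strategies.

An equilibrium exists by Nash's theorem, so there is exactly one. It induces $x$ and pays $w$. The cost is at most $\gamma+O(\eta)+\lambda$, which is less than $\varepsilon$ for small $\eta$ and $\lambda$. ∎

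## 9. Hyperstability, zero-sum games and Markov games

*Proof of Theorem 2.* The implication (3)⇒(1) is the known consequence of the invariance and continuity of the index. The implication (1)⇒(2) is immediate.

Suppose (3) fails. From each component of nonzero index choose a point outside $T$, and let $S$ be the finite set of these points. The set $W_0$ is the set of equilibria. So Theorem 1(b), with $c=0$, gives modifications of the one game $G^K$ that implement $S$ at arbitrarily small cost.

The profiles of $G^K$ that induce points outside $S$ form an open neighborhood of the set corresponding to $T$. None of these modifications has an equilibrium there. So (2) fails. ∎

**Corollary 7.** *If $G$ is a two-player zero-sum game, then $\pi_G(x,w)=d(x,w)$ for all $x$ and $w$.*

*Proof.* Each $G\oplus g$ has the same best replies as a zero-sum game, so its equilibria form a nonempty convex set. Thus the compact set $E_c$ maps onto the cube $[-c,c]^A$ with connected fibers. So $E_c$ is connected, and so is $W_c$. It follows that $\kappa(\{x\})\le d(x,w)$. ∎

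Now consider an $n$-player Markov game with finitely many states, horizon $H$, reward vectors $u_h(s,\cdot)$, transitions $P_h$ and initial distribution $\mu$. Give every action $K$ labels, which the transitions ignore. The cost of a modification is the largest change of a reward.

For an array $V$ of vectors $V_h(s)\in\mathbb R^n$ with $V_{H+1}=0$, define the stage games
$$G^V_{h,s}=u_h(s,\cdot)+\sum_{s'}P_h(s'\mid s,\cdot)\,V_{h+1}(s').$$

**Corollary 8.** *Let $(x_h(s))$ be any Markov policy profile, and let $\mathcal V\subseteq\mathbb R^n$ be nonempty. Consider modifications with exactly one Markov perfect equilibrium, which induces this profile and has value in $\mathcal V$. Their infimum cost is*
$$\inf\Big\{\max_{h,s}\ \pi_{G^V_{h,s}}\big(x_h(s),V_h(s)\big)\ :\ \sum_s\mu(s)V_1(s)\in\mathcal V\Big\}.$$

*Proof.* Markov perfect equilibria arise by choosing an equilibrium in each stage game, backward in time. So there is exactly one if and only if each stage game met in this process has exactly one equilibrium.

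If the resulting values are $V$, the modified stage game at $(h,s)$ is a modification of $(G^V_{h,s})^K$, with cost equal to the reward change there. Theorem 1(a) gives the lower bound. Conversely, given $V$, apply Theorem 1(c) at every $(h,s)$ and use backward induction. ∎

## 10. Complexity

*Proof of Theorem 3.* First, the infimum defining $\kappa(\{x\})$ is attained. To see this, suppose a charged component $D$ of $W_c$ misses $x$. Choose disjoint open neighborhoods of the components of $W_c$, with that of $D$ missing $x$. They cover $W_{c'}$ for $c'$ slightly larger than $c$, so a charged component of $W_{c'}$ also misses $x$. Hence $\kappa(\{x\})\le c$ if and only if $x$ lies in every charged component of $W_c$.

**Membership in PSPACE.** The set $W_c$ is a union of polytopes, one for each pair of nonempty action subsets. The polytope consists of the profiles supported in those subsets at which all their actions are within $2c$ of optimal. Linear programming decides whether two such polytopes meet. By Savitch's theorem, connectivity in $W_c$ is decidable in polynomial space.

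For two players, $F$ is piecewise affine, with one explicit polyhedral piece for each pair of supports. For small $\delta>0$, the vector $g(\delta)=(\delta,\delta^2,\dots,\delta^m)$ avoids any given finite set of hyperplanes. It therefore avoids the images of singular pieces and of boundaries of pieces.

The index of a component is then the sum of the Jacobian signs at those solutions of $F(z)=g(\delta)$ for which $r(z)$ converges into the component as $\delta\to0$. On each nonsingular piece, linear algebra gives the candidate solution as a polynomial in $\delta$. Its membership in the piece is a lexicographic sign test. Enumerating the pieces takes polynomial space. This decides both problems, the first by Theorem 2.

**Hardness.** Given proper 4-colorings $\chi_0,\chi_1$ of a graph, it is PSPACE-complete to decide whether they are joined by a sequence of proper colorings that changes one vertex at a time [BC]. We encode this in an imitation game [McT].

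Let the graph have $N$ vertices. Each player has an action $(\nu,k)$ for every vertex $\nu$ and color $k$, and one further action $*$. For a mixed strategy $y$, put $Y_\nu=\sum_ky_{\nu k}$ and $\bar Y=\frac1N\sum_\nu Y_\nu$. Define a matrix $R$ by
$$(Ry)_*=0,\qquad(Ry)_{\nu k}=\bar Y-Y_\nu-\sum_{\nu'\sim\nu}y_{\nu'k}-y_*\mathbf 1[k\ne\chi_1(\nu)].$$
At $(\xi,y)$ the two players receive $\xi^\top Ry$ and $\xi^\top y$. We have
$$y^\top Ry=-\sum_\nu(Y_\nu-\bar Y)^2-\sum_{\nu,k}\sum_{\nu'\sim\nu}y_{\nu k}y_{\nu'k}-y_*\sum_\nu\sum_{k\ne\chi_1(\nu)}y_{\nu k}\le0.$$
Let $Z$ be the set of mixed strategies $y$ where equality holds.

In equilibrium, $\operatorname{supp}y\subseteq\operatorname{supp}\xi$, so $y$ is a best reply for player 1 against $y$. Comparing with $*$ gives $y\in Z$. Conversely, if $y\in Z$, then $Ry\le0$ with equality on $\operatorname{supp}y$. Taking $\xi$ uniform on that support gives an equilibrium. For fixed $y$ the equilibrium strategies $\xi$ form a convex set, so equilibrium components correspond to components of $Z$.

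For a proper coloring $\chi$, let $y^\chi$ be uniform on the actions $(\nu,\chi(\nu))$. The set $Z$ is the union of:

- the segment from $y^{\chi_1}$ to $*$;
- the polytopes $\prod_\nu\frac1N\Delta(L_\nu)$, where the $L_\nu$ are nonempty color sets, disjoint at adjacent vertices.

The vertices of these polytopes are the proper colorings, and their edges are the single recolorings. Two of them meet only if they share a vertex. So $y^{\chi_0}$ is connected to $*$ in $Z$ exactly when $\chi_0$ can be recolored to $\chi_1$.

Finally, give player 1 a bonus $\delta>0$ for playing $*$. Every equilibrium then satisfies $y^\top Ry+\delta y_*\ge\delta$, so $y=*$. Hence the component containing $*$ is the only one of nonzero index.

For $x=(y^{\chi_0},y^{\chi_0})$, it follows that $x$ lies in a hyperstable set if and only if $\kappa(\{x\})=0$, and this holds if and only if the recoloring exists. ∎
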